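\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbf{R}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\diam}{\operatorname{diam}}
\begin{document}

\title{Eigenvalue multiplicities for convex domains and convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $k$-th Dirichlet eigenvalue of a convex plane domain has multiplicity at most $C\sqrt{k}$, where $C$ is an absolute constant. The classical bounds that are uniform in the domain grow linearly with $k$. The result holds for all Schr\"odinger operators in the plane with a confining convex potential, and in that class the exponent $1/2$ is optimal. It follows from an estimate valid in every dimension $d$: the multiplicity of an eigenvalue $\lambda$ is at most $C_d\lambda^{(d-1)/2}$ times the volume of the classically allowed region divided by its diameter. Anisotropic oscillators show that this is sharp, up to the constant, for every eccentricity. For $d\geq3$ we deduce the optimal bound $C_dk^{1-1/d}$ for all eigenvalues that are at least twice the first one. No regularity is assumed. We also find the sharp bound for the order of vanishing of Dirichlet eigenfunctions of a convex domain.\medskip

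\noindent\textbf{Mathematics Subject Classification:} Primary 35P15; Secondary 35B60, 35J10, 81Q10.
\end{abstract}

\section{Introduction}

Let $\lambda_1<\lambda_2\leq\lambda_3\leq\dots$ be the eigenvalues of the problem
\begin{equation}
-\Delta u+Vu=\lambda u\quad\text{in }\Omega\subset\R^d,\qquad u=0\quad\text{on }\partial\Omega. \label{EP}
\end{equation}
An old problem in spectral geometry asks how large the multiplicity of $\lambda_k$ can be, in terms of $k$ alone. In the standard examples of high degeneracy, the isotropic oscillator and the Laplacian of the round sphere, multiplicities grow like $k^{1-1/d}$. One would like to know for which classes of operators this is the largest possible rate, with a constant that does not depend on the operator. Two kinds of general information are available.\medskip

\noindent\textbf{Topological bounds.} In dimension two, a large eigenspace contains a function that vanishes to high order at a given point. Comparing its nodal pattern with Courant's theorem gives a bound on the multiplicity. This method is due to Cheng \cite{Ch}, and was refined by Besson \cite{Be} and Nadirashvili \cite{N}. For plane domains it yields
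\[
\mult(\lambda_k)\leq2k-1.
\]
Improvements of the additive constant are the subject of \cite{HHN,HMN,BH}; see also \cite{CLZ1} for recent work on general plane domains. The estimates obtained from Cheng's method are uniform, but linear in $k$.

In higher dimensions there is no such bound without a geometric hypothesis \cite{CdV}, not even for smooth star-shaped domains \cite{CLZ2}. Bounds linear in $k$ for manifolds satisfying curvature conditions can be found in \cite{HKP}.\medskip

\noindent\textbf{Weyl asymptotics.} A multiplicity is a jump of the counting function, so it is controlled by the remainder in Weyl's law. For a fixed smooth domain this gives $O(k^{1-1/d})$ \cite{Se}, and for a fixed Lipschitz domain the same bound with an extra logarithm (see \cite{NS}).

Here the exponent is the expected one, but the constant depends on the domain. Convexity does not remove this dependence. In the plane the natural size of the remainder is $|\partial\Omega|\sqrt{\lambda}$, and for a long rectangle of width one and $\lambda_k$ close to $2\pi^2$ this is of order $k$.\medskip

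\noindent\textbf{Convex domains and potentials.} We show that the square root law holds uniformly in the plane when $\Omega$ and $V$ are convex (Theorem \ref{ThmK}). This determines the order of the maximal multiplicity in that class. To our knowledge, no uniform bound of this order was known, even for $V=0$.

The reason is that the multiplicity is governed by a single cross-section of the allowed region, transverse to its longest axis, and not by its boundary (Theorem \ref{ThmW}). We prove that all eigenfunctions satisfy a weighted doubling inequality on a slab a few wavelengths thick around that cross-section. The constant depends only on $d$, however long the region is.

Several ingredients of the proof are classical. The favourable sign of the Rellich identity on convex domains was used for unique continuation by Adolfsson, Escauriaza and Kenig \cite{AEK}. Radial Carleman weights with a parameter proportional to the frequency go back to Donnelly and Fefferman \cite{DF}. The way we absorb the potential, using only a one-sided bound on its radial derivative, is close to the energy method of Cardoso and Vodev \cite{CV} and Datchev \cite{Da}. The passage from doubling to a bound on the dimension is the argument of Colding and Minicozzi \cite{CM}, in the form given by Kleiner \cite{Kl}. What we add is the use of two Carleman weights, centred far away on opposite sides of the slab, in an inequality that loses no power of their distance.\medskip

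\noindent\textbf{Notation and conventions.} Throughout, $d\geq2$ and $\Omega\subset\R^d$ is a nonempty open convex set, possibly unbounded. The potential $V:\Omega\to[0,\infty)$ is convex, is normalized by $\inf V=0$, and has bounded sublevel sets
\[
K_\lambda:=\{x\in\Omega:V(x)\leq\lambda\}.
\]
The Dirichlet Laplacian of a bounded convex domain is the case $V=0$, in which $K_\lambda=\Omega$.

Problem (\ref{EP}) is defined by the form $\int(|\nabla v|^2+Vv^2)$ on
\[
\mathcal{Q}:=\Big\{v\in H^1_0(\Omega):\int Vv^2<\infty\Big\}.
\]
Its spectrum is discrete and positive. Eigenvalues are repeated according to multiplicity.

Functions are real and are extended by zero outside $\Omega$. We write $|K|$ for Lebesgue measure and set $\alpha:=(d-2)/2$. The letters $C,c$ denote positive constants that depend only on $d$.

\section{Statement of the results}

We begin with the geometric estimate.

\begin{theorem}\label{ThmW}
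Every eigenvalue $\lambda$ of (\ref{EP}) satisfies
\begin{equation}
\mult(\lambda)\leq C\,\lambda^{(d-1)/2}\,\frac{|K_\lambda|}{\diam K_\lambda}. \label{width}
\end{equation}
\end{theorem}

For a convex plane domain, the quotient in (\ref{width}) is comparable to the minimal width. Thus the multiplicity is bounded by a constant times the number of wavelengths that fit across the domain. The next theorem expresses this in terms of the index.

\begin{theorem}\label{ThmK}
The following hold, with constants independent of $\Omega$ and $V$.\medskip

i) If $d=2$, then $\mult(\lambda_k)\leq C\sqrt{k}$ for every $k\geq1$.\medskip

ii) If $d\geq3$, then $\mult(\lambda_k)\leq Ck^{1-1/d}$ whenever $\lambda_k\geq2\lambda_1$.
\end{theorem}

Both theorems are optimal up to the value of $C$. Take $\Omega=\R^d$ and $V=\sum\omega_i^2x_i^2$, with integers $1=\omega_1\leq\dots\leq\omega_d$. The multiplicity of $\lambda=\lambda_1+2n$ is the number of tuples of nonnegative integers $(n_2,\dots,n_d)$ with $\sum_{i\geq2}\omega_in_i\leq n$. If $\lambda\geq2\lambda_1$, then $n\geq\lambda/4$, so this number is at least $c\prod_{i\geq2}(\lambda/\omega_i)$. That is the order of the right side of (\ref{width}). When all $\omega_i$ equal one, it is also the order of $k^{1-1/d}$.

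\begin{remark}
We do not know whether the condition $\lambda_k\geq2\lambda_1$ can be removed from ii). In the remaining range the proof gives $\mult(\lambda_k)\leq C\prod_{i=2}^{d-1}(a_i/a_d)$, where $a_1\geq\dots\geq a_d$ are the semi-axes of the John ellipsoid of $K_{\lambda_k}$. Nor do we claim that the exponents are optimal in the subclass $V=0$.
\end{remark}

For $V=0$, the variational inequality behind these theorems also gives an estimate with the best constant. Let $j_\mu$ be the first positive zero of the Bessel function $J_\mu$.

\begin{proposition}\label{PropB}
Let $V=0$, $P\in\Omega$ and $\Omega\subset B(P,R)$. If a nonzero eigenfunction with eigenvalue $\lambda$ vanishes to order $m\geq1$ at $P$, then
\[
j_{m+\alpha}\leq R\sqrt{\lambda}.
\]
For every $m$, equality is attained when $\Omega=B(P,R)$. In particular, $\mult(\lambda)\leq2R\sqrt{\lambda}+1$ if $d=2$.
\end{proposition}

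Section \ref{SecC} collects the consequences of convexity that we need. The doubling inequality is proved in Section \ref{SecD}, the two theorems in Section \ref{SecP}, and Proposition \ref{PropB} in Section \ref{SecB}.

\section{\label{SecC}Convex potentials}

All our statements are invariant under dilations. From now on we assume that the eigenvalue under consideration is $\lambda=1$, and we call its eigenfunctions simply eigenfunctions. We write $K:=K_1$ and
\[
Q(v,f):=\int\big(\nabla v\cdot\nabla f+(V-1)vf\big),\qquad Q(v):=Q(v,v).
\]

The set $K$ is bounded and convex, with nonempty interior. By John's theorem \cite{J}, after a rigid motion,
\[
E\subset K\subset d\,\overline{E},\qquad E:=\Big\{\sum x_i^2/a_i^2<1\Big\},\qquad a_1\geq\dots\geq a_d>0.
\]
In particular, $|K|/\diam K$ is comparable to $a_2\cdots a_d$.

\begin{lemma}\label{LemG}
We have $a_d\geq c$, and
\begin{equation}
|x_i|\leq5d\,(1+V(x))\,a_i\qquad\text{for all }x\in\Omega,\ 1\leq i\leq d. \label{growth}
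\end{equation}
\end{lemma}

\begin{proof}
Choose $z\in\Omega$ with $V(z)\leq1/2$, and put $s=1+V(x)$. By convexity $z+(x-z)/(2s)\in K$. Hence $|x_i-z_i|\leq4ds\,a_i$, which gives (\ref{growth}).

Let $u$ be a normalized eigenfunction, so that $\int(|\nabla u|^2+Vu^2)=1$. At least $3/4$ of its mass lies in $\{V\leq4\}$, and therefore in $\{|x_d|\leq25d\,a_d\}$. The integral of $u^2$ over a hyperplane $\{x_d=\text{const}\}$ is at most $2\|u\|\|\partial_du\|\leq2$. Thus $3/4\leq100d\,a_d$.
\end{proof}

The next lemma is a one-sided Rellich identity. We obtain it from an inner variation, so that no regularity of $\partial\Omega$ or $V$ is needed.

\begin{lemma}\label{LemR}
Let $P\in\Omega$, $r=|x-P|$, and let $v_r$ denote the radial derivative. Suppose that $v\in\mathcal{Q}$ and $g\in L^2$ satisfy
\begin{equation}
Q(v,f)=\int gf\qquad\text{for all }f\in\mathcal{Q}. \label{inh}
\end{equation}
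Let $\eta=\eta(r)\geq0$ be smooth and constant near $r=0$, with $r\eta$ and $r\eta'$ bounded. Set $e:=|\nabla v|^2+(V-1)v^2$. Then
\begin{equation}
\int\Big[2r\eta'v_r^2-\big((d-2)\eta+r\eta'\big)e+\eta\big(2+V(P)-3V\big)v^2\Big]\geq2\int g\,\eta\,rv_r. \label{Rel}
\end{equation}
\end{lemma}

\begin{proof}
Translate so that $P=0$. Let $X(x)=\eta(r)x$ and $\Phi_\varepsilon=\mathrm{Id}+\varepsilon X$. For small $\varepsilon>0$ this is a bi-Lipschitz diffeomorphism of $\R^d$. Its inverse has the form
\[
\Phi_\varepsilon^{-1}(y)=(1-\delta_\varepsilon(y))\,y,\qquad 0\leq\delta_\varepsilon<1,
\]
and $\delta_\varepsilon/\varepsilon\to\eta$ pointwise and boundedly. Convexity gives $\Phi_\varepsilon^{-1}(\Omega)\subset\Omega$ and
\[
V\circ\Phi_\varepsilon^{-1}\leq V+\delta_\varepsilon\,(V(0)-V)\qquad\text{on }\Omega.
\]
It follows that $v_\varepsilon:=v\circ\Phi_\varepsilon$ belongs to $\mathcal{Q}$. Changing variables and using dominated convergence, we find
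\begin{equation}
\limsup_{\varepsilon\to0^+}\frac{Q(v_\varepsilon)-Q(v)}{\varepsilon}\leq\int\Big[2\,\nabla v\cdot(DX)\nabla v-e\operatorname{div}X+\eta\,(V(0)-V)v^2\Big]. \label{up}
\end{equation}

On the other hand, (\ref{inh}) and $V\geq0$ give
\[
Q(v_\varepsilon)-Q(v)=2Q(v,v_\varepsilon-v)+Q(v_\varepsilon-v)\geq2\int g\,(v_\varepsilon-v)-\|v_\varepsilon-v\|^2.
\]
Since $X$ is bounded, $(v_\varepsilon-v)/\varepsilon\to\eta\,rv_r$ in $L^2$. So the right side of (\ref{up}) is at least $2\int g\,\eta\,rv_r$. To obtain (\ref{Rel}), substitute
\[
\nabla v\cdot(DX)\nabla v=\eta|\nabla v|^2+r\eta'v_r^2,\qquad\operatorname{div}X=d\eta+r\eta',\qquad|\nabla v|^2=e+(1-V)v^2.
\]
\end{proof}

Finally we record a weighted Caccioppoli inequality. Write $x=(x_1,x')$ and $S_s:=\{|x_1|<s\}$. Let $W=W(x')$ be positive and bounded, with $|\nabla W|\leq AW$. For every eigenfunction $u$ and $0<s<s'$,
\begin{equation}
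\int_{S_s}W\big(|\nabla u|^2+Vu^2\big)\leq C\big(1+A^2+(s'-s)^{-2}\big)\int_{S_{s'}}Wu^2. \label{Cac}
\end{equation}
This follows from $Q(u,\zeta^2Wu)=0$ and the Cauchy--Schwarz inequality, where $\zeta(x_1)$ is a cut-off equal to one on $S_s$ and supported in $S_{s'}$.

\section{\label{SecD}Doubling across a slab}

Given $R\geq1$, define
\[
n(r):=2R\Big(1+\frac{R^2}{R^2+r^2}\Big),\qquad\eta(r):=\exp\Big(-2\int_1^r n(s)\,\frac{ds}{s}\Big).
\]
A dot will denote the derivative with respect to $t=\log r$. We have $\dot n=-4R^3r^2/(R^2+r^2)^2$, and therefore
\begin{equation}
2R\leq n\leq4R,\qquad-R\leq\dot n\leq0,\qquad n|\dot n|\geq3r^2\ \text{ for }r\leq R. \label{nprop}
\end{equation}
In particular $\eta(r)\leq r^{-4R}$ for $r\geq1$.

\begin{lemma}\label{LemCar}
Let $P\in K$ and $K\subset\overline{B}(P,R)$. Suppose that $v\in\mathcal{Q}$ satisfies (\ref{inh}) and vanishes near $P$. In polar coordinates $x=P+e^t\theta$, set $w:=\eta^{1/2}r^\alpha v$. Then
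\begin{equation}
\iint\dot w^2\,dt\,d\theta\leq\int\Big(\frac rR\Big)^2\eta\,g^2\,dx. \label{Car}
\end{equation}
\end{lemma}

\begin{proof}
Since $v$ vanishes near $P$, we may modify $\eta$ there and apply Lemma \ref{LemR}. Note that $2+V(P)-3V\leq3(1-V)\leq3\cdot\mathbf{1}_{\{r\leq R\}}$. Put
\[
\nu:=n-\alpha,\qquad b:=-(d-2)\eta-r\eta'=2\nu\eta,\qquad\xi:=rv_r-\nu v.
\]
Taking $f=bv$ in (\ref{inh}) gives $\int be=\int gbv-\int b'vv_r$. We use this to eliminate $e$ from (\ref{Rel}):
\begin{equation}
\int\Big[4n\eta\,v_r^2+b'vv_r-3\eta\,\mathbf{1}_{\{r\leq R\}}v^2\Big]dx\leq-2\int g\,\eta\,\xi\,dx. \label{C1}
\end{equation}
As $rb'=2\eta(\dot n-2n\nu)$, the integrand on the left equals
\[
\frac{\eta}{r^2}\Big[4n\xi^2+(4n\nu+2\dot n)\,v\xi+\big(2\nu\dot n-3r^2\mathbf{1}_{\{r\leq R\}}\big)v^2\Big].
\]

Now $dx=r^d\,dt\,d\theta$ and $\dot w=\eta^{1/2}r^\alpha\xi$. Both $w$ and $\dot w$ lie in $L^2(dt\,d\theta)$, so we may integrate by parts:
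\[
\iint4n\nu\,w\dot w=-\iint2(n+\nu)\,\dot n\,w^2.
\]
With $G:=\eta^{1/2}r^{\alpha+2}g$, inequality (\ref{C1}) becomes
\[
\iint\Big[4n\dot w^2+2\dot n\,w\dot w+\big(2n|\dot n|-3r^2\mathbf{1}_{\{r\leq R\}}\big)w^2\Big]\leq-2\iint G\dot w.
\]
We have $2|\dot n\,w\dot w|\leq n|\dot n|w^2+(|\dot n|/n)\dot w^2$. By (\ref{nprop}), the left side is then at least $6R\iint\dot w^2$. Hence $\iint\dot w^2\leq(3R)^{-2}\iint G^2$. Since $\iint G^2\,dt\,d\theta=\int r^2\eta\,g^2\,dx$, this proves (\ref{Car}).
\end{proof}

We have kept only the derivative term in (\ref{Car}). Combined with the Poincar\'e inequality over a short distance, it gives an estimate in which the length $a_1$ does not appear.

\begin{proposition}\label{PropD}
Suppose that $a_1\geq12$. There is a bounded function $W(x')>0$, with $|\nabla W|\leq CW$, such that every eigenfunction $u$ satisfies
\begin{equation}
\int_{S_3}Wu^2\leq C\int_{S_2}Wu^2. \label{doub}
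\end{equation}
Moreover, an eigenfunction that vanishes on $S_2$ is identically zero.
\end{proposition}

\begin{proof}
Let $L:=a_1/2\geq6$, $R:=(2d+1)L$ and $P:=(-L,0)$. Then $P\in K\subset\overline{B}(P,R)$. Fix a smooth function $\chi(x_1)$ equal to $0$ for $x_1\leq0$ and to $1$ for $x_1\geq1$. The function $v:=\chi u$ satisfies (\ref{inh}) with
\[
g=-2\chi'\partial_1u-\chi''u,
\]
which vanishes outside $S_1$.

A ray from $P$ with direction $\theta$, $\theta_1>0$, crosses $\{0<x_1<3\}$ when $L<r\theta_1<L+3$. In the variable $t$ this is an interval of length at most $3/L$, and $w$ vanishes at its left end. The one-dimensional Poincar\'e inequality and Lemma \ref{LemCar} give
\begin{equation}
\int_{\{0<x_1<3\}}\Big(\frac Lr\Big)^2\eta\,v^2\,dx=L^2\iint_{\{0<x_1<3\}}w^2\,dt\,d\theta\leq9\int\Big(\frac rR\Big)^2\eta\,g^2\,dx. \label{half}
\end{equation}

Let $\rho(x'):=(L^2+|x'|^2)^{1/2}$, and define
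\[
W_j:=(\rho/L)^j\,\eta(\rho),\qquad-2\leq j\leq2.
\]
For $r\geq L/2$ we have $|\eta'/\eta|=2n/r\leq C$. Thus the functions $W_j$, which are bounded, satisfy $|\nabla W_j|\leq CW_j$. On $S_3$ we have $|r-\rho|\leq3$, so $r$ is comparable to $\rho$ and $\eta(r)$ is comparable to $\eta(\rho)$.

The same argument applies on the side $x_1<0$ with centre $(L,0)$, and it produces the same functions $W_j$. Adding the two versions of (\ref{half}), and using $W_{-2}\leq W_2$ on $S_1$, we get
\begin{equation}
\int_{S_3}W_{-2}\,u^2\leq C\int_{S_1}W_2\,\big(u^2+|\nabla u|^2\big)\leq C\int_{S_{6/5}}W_2\,u^2. \label{two}
\end{equation}
The last step is (\ref{Cac}).

It remains to replace $W_2$ by $W_{-2}$. By (\ref{growth}), $\rho/L\leq C(1+V)$ on $\Omega$. So (\ref{Cac}) yields, for $j=2,1,0,-1$,
\[
\int_{S_s}W_j\,u^2\leq C\int_{S_s}W_{j-1}(1+V)u^2\leq C\int_{S_{s+1/5}}W_{j-1}\,u^2.
\]
Four applications, starting from $s=6/5$, turn (\ref{two}) into (\ref{doub}) with $W:=W_{-2}$.

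Finally, if $u=0$ on $S_2$, then $g=0$. Lemma \ref{LemCar} gives $\dot w=0$, hence $\chi u=0$. By the same argument on the other side, $u=0$.
\end{proof}

\section{\label{SecP}Proof of Theorems \ref{ThmW} and \ref{ThmK}}

\begin{proof}[Proof of Theorem \ref{ThmW}]
If $a_1\geq12$, let $S:=S_2$ and take $W$ from Proposition \ref{PropD}. If $a_1<12$, let $S:=\R^d$ and $W:=1$. In both cases every eigenfunction satisfies
\begin{equation}
\int_SW\big(|\nabla u|^2+Vu^2\big)\leq C_1\int_SWu^2, \label{rev}
\end{equation}
with $C_1$ depending only on $d$, and the right side vanishes only if $u=0$. In the first case this follows from (\ref{Cac}) and Proposition \ref{PropD}. In the second it is the identity $Q(u)=0$.

Let $\varepsilon$ be the reciprocal of a positive integer, and tile $S$ by cubes of side $\varepsilon$. Let $\mathcal{F}$ be the family of those cubes that meet $\{x\in\Omega:V(x)\leq\varepsilon^{-2}\}$. By Lemma \ref{LemG}, in both cases
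\begin{equation}
\#\mathcal{F}\leq C(d,\varepsilon)\,a_2\cdots a_d. \label{count}
\end{equation}

Suppose that an eigenfunction $u$ has mean zero on each cube of $\mathcal{F}$. Recall that $u$, extended by zero, belongs to $H^1(\R^d)$. On the cubes of $\mathcal{F}$ the Poincar\'e inequality gives $\int u^2\leq\varepsilon^2\int|\nabla u|^2$. On all other cubes $\int u^2\leq\varepsilon^2\int Vu^2$. Since $W$ varies by a bounded factor on each cube,
\[
\int_SWu^2\leq C_2\,\varepsilon^2\int_SW\big(|\nabla u|^2+Vu^2\big)\leq C_1C_2\,\varepsilon^2\int_SWu^2,
\]
where $C_2$ depends only on $d$. Fix $\varepsilon=\varepsilon(d)$ so that $C_1C_2\varepsilon^2<1$. Then $u=0$.

The map that sends an eigenfunction to its means on the cubes of $\mathcal{F}$ is therefore injective. Together with (\ref{count}), this gives $\mult(1)\leq Ca_2\cdots a_d$, which is (\ref{width}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmK}]
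We normalize $\lambda_k=1$. Suppose first that $\lambda_1\leq1/2$, in any dimension $d\geq2$. We claim that
\begin{equation}
k\geq c\,|K|. \label{low}
\end{equation}

Take a smooth partition $\sum\chi_j^2=1$ of $\R^d$ with $\sum|\nabla\chi_j|^2\leq1/8$ and with supports of diameter at most $D=D(d)$. If $\psi$ is a normalized ground state, then
\[
\sum_j\int\big(|\nabla(\chi_j\psi)|^2+V(\chi_j\psi)^2\big)=\lambda_1+\sum_j\int|\nabla\chi_j|^2\psi^2\leq\frac58.
\]
So some nonzero $f=\chi_j\psi$ has Rayleigh quotient at most $5/8$. For $P\in K$, define $f_P$ by
\[
f_P\big(\tfrac9{10}y+\tfrac1{10}P\big):=f(y).
\]
By convexity of $\Omega$ and $V$, the function $f_P$ belongs to $\mathcal{Q}$, and its Rayleigh quotient is at most
\[
\Big(\frac{10}9\Big)^2\cdot\frac58+\frac1{10}<1.
\]
If $|P-P'|\geq10D$, then $f_P$ and $f_{P'}$ have disjoint supports. A maximal $10D$-separated subset of $K$ has at least $c|K|$ points. By the min-max principle there are at least that many eigenvalues smaller than $1$, which proves (\ref{low}).

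Since $\diam K\geq c|K|^{1/d}$, Theorem \ref{ThmW} now gives
\[
\mult(\lambda_k)\leq C|K|^{1-1/d}\leq Ck^{1-1/d}.
\]
This proves ii), and also i) when $\lambda_k\geq2\lambda_1$.

Suppose next that $\lambda_1>1/2$. Choose $z\in\Omega$ with $V(z)\leq1/8$. The set $\frac78z+\frac18K$ contains a ball of radius $a_d/8$, and $V\leq1/4$ on it. Testing with the first Dirichlet eigenfunction of this ball gives $1/2<\lambda_1\leq1/4+Ca_d^{-2}$. Thus $a_d\leq C$, and Theorem \ref{ThmW} yields
\[
\mult(\lambda_k)\leq Ca_2\cdots a_d\leq C\prod_{i=2}^{d-1}\frac{a_i}{a_d}.
\]
For $d=2$ the last product is empty, so the multiplicity is bounded by an absolute constant. This completes the proof of i).
\end{proof}

\section{\label{SecB}The order of vanishing}

In this section we prove Proposition \ref{PropB}. We compare a frequency function of Almgren's type (see \cite{GL,AEK}) with that of a Bessel function.

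Let $\lambda=1$ and $P=0$, and let $u$ vanish to order exactly $m$ at the origin. Write $B_r=B(0,r)$ and set
\[
I(r):=\int_{B_r}u^2,\qquad H(r):=\int_{\partial B_r}u^2,\qquad D(r):=\int_{B_r}\big(|\nabla u|^2-u^2\big).
\]
These functions are locally absolutely continuous on $(0,\infty)$. Testing the equation with radial multiples of $u$ shows that $D(r)=\int_{\partial B_r}uu_r$ for almost every $r$. Hence $H'=(d-1)H/r+2D$.

Apply Lemma \ref{LemR} with $V=0$, $g=0$ and $\eta(r)=\int_r^\infty\kappa$, where $0\leq\kappa\in C_c^\infty(0,\infty)$ is arbitrary. We obtain, for almost every $r$,
\begin{equation}
rD'\geq2r\int_{\partial B_r}u_r^2+(d-2)D-2I. \label{Dp}
\end{equation}
Where $H>0$, put
\[
y:=(H/r)^{1/2},\qquad\beta:=\dot y/y=\alpha+rD/H,\qquad F:=I/y^2.
\]
The Cauchy--Schwarz inequality gives $D^2\leq H\int_{\partial B_r}u_r^2$. Together with (\ref{Dp}) and $I'=H$, this implies
\begin{equation}
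\dot\beta\geq-2F,\qquad\dot F=r^2-2\beta F. \label{sys}
\end{equation}
The Taylor expansion of $u$ shows that $\beta\to m+\alpha$ and $F\to0$ as $r\to0$.

Fix $0<\mu<m+\alpha$. On $(0,j_\mu)$ define
\[
\beta_\mu:=\dot J_\mu/J_\mu,\qquad F_\mu:=J_\mu^{-2}\int_0^rsJ_\mu(s)^2\,ds.
\]
Bessel's equation reads $\ddot J_\mu=(\mu^2-r^2)J_\mu$. It implies Lommel's identity $2\int_0^rsJ_\mu^2\,ds=\dot J_\mu^2+(r^2-\mu^2)J_\mu^2$. So $(\beta_\mu,F_\mu)$ satisfies (\ref{sys}) with equality, and consequently
\[
\frac{d}{dt}\big[J_\mu^2\,(F_\mu-F)\big]=2J_\mu^2\,(\beta-\beta_\mu)F,\qquad\frac{d}{dt}(\beta-\beta_\mu)\geq2(F_\mu-F).
\]

Let $(0,r_1)$ be the largest interval of this form in $(0,j_\mu)$ on which $H>0$ and $\beta>\beta_\mu$. It is nonempty because $\beta_\mu\to\mu$ at the origin. On this interval the first relation gives $F<F_\mu$, and the second then shows that $\beta-\beta_\mu$ increases. The quotient $y/J_\mu$ increases as well. If $r_1<j_\mu$, both defining inequalities would therefore hold at $r_1$ and slightly beyond, contrary to maximality.

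Thus $H>0$ on $(0,j_\mu)$, and so $j_\mu\leq R$. The zero $j_\mu$ is a continuous increasing function of $\mu$, with $j_\mu>\mu$ \cite[Chapter XV]{W}. Letting $\mu\uparrow m+\alpha$ gives $j_{m+\alpha}\leq R$.

On the ball of radius $j_{m+\alpha}$, equality is attained by $r^{-\alpha}J_{m+\alpha}(r)Y(\theta)$, where $Y$ is a spherical harmonic of degree $m$.

Finally, let $d=2$. The leading Taylor term of an eigenfunction at $P$ is a homogeneous harmonic polynomial, and we have shown that its degree is at most $R$. Filtering the eigenspace by the order of vanishing gives $\mult(1)\leq2R+1$. This completes the proof of Proposition \ref{PropB}.

\end{document}
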